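# Real roots of flow polynomials are bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flow polynomial of every bridgeless graph is positive for all real $q\ge 10^{130}$. The best previous bound on real flow roots was $2\log_2 n$ for graphs with $n$ vertices. More generally, we prove Royle's conjecture on real roots of characteristic polynomials in minor-closed classes of matroids. The same argument refutes the remaining case of a conjecture of Jackson and Sokal, and proves Szegedy's conjecture on coset covers of abelian groups.

## 1. Introduction

The characteristic polynomial of a matroid $M$ with ground set $E$ and rank function $r$ is
$$\chi_M(q)=\sum_{A\subseteq E}(-1)^{|A|}q^{r(M)-r(A)}.$$
It vanishes if $M$ has a loop, and deleting one of two parallel elements does not change it. The flow polynomial $F_G$ of a graph $G$ is the characteristic polynomial of its cographic matroid. At a positive integer $q$ it counts nowhere-zero $\mathbb Z_q$-flows.

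### Previous results

Seymour [16] proved that $F_G(q)>0$ for bridgeless $G$ and all *integers* $q\ge6$. Welsh conjectured positivity for all real $q>4$, which Haggard, Pearce and Royle [6] disproved. Jacobsen and Salas [10] found real roots accumulating near $5.235$. They conjectured positivity for $q\ge 6$, but noted that real flow roots might have no upper bound at all. The existence of some absolute bound is stated as a conjecture in Dong's survey [3].

The best general bound I know of is Jackson's [8]: $F_G(q)>0$ for $q\ge2\log_2|V(G)|$. It rests on Oxley's reduction along a small cocircuit [13], which for flows means a short cycle. That reduction gives no uniform bound for graphs of large girth.

Royle [15] conjectured that real roots of characteristic polynomials are bounded in every minor-closed class of matroids, representable over a fixed finite field, that omits some graphic matroid. This was known for classes of graphic matroids (Woodall and Thomassen; see [1]) and for bounded tree-width (Chun, Hall, Merino and Noble [1]).

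### New results

**Theorem 1.** For every bridgeless graph $G$ and every real $q\ge10^{130}$, we have $F_G(q)>0$.

**Theorem 2.** Let $d\ge1$, and let $M$ be a loopless matroid such that every simple minor $M'$ has at most $d\,r(M')$ elements. Then $\chi_M(q)\ge(q/2)^{r(M)}$ for all real $q\ge10^{100d}$.

This gives a characterization that contains Royle's conjecture.

**Corollary 3.** The real roots of the characteristic polynomials of the loopless matroids in a minor-closed class are bounded above if and only if the class omits some line $U_{2,n}$ and some $M(K_n)$.

Let $Z_G(q,v)=\sum_{A\subseteq E}q^{\kappa(A)}v^{|A|}$, where $\kappa(A)$ is the number of components of $(V,A)$. Jackson and Sokal [9] conjectured that the real zeros of these polynomials are dense in certain regions, including $q>32/27$, $v<0$. Ok and Perrett [12] proved the conjecture except where $q>4$ and $v<-q$. It fails there.

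**Corollary 4.** If $q\ge10^{130}$ and $v<-q$, then $(-1)^{|E|}Z_G(q,v)>0$ for every graph $G=(V,E)$.

A cover is *irredundant* if no member can be omitted. Strengthening a question of Pyber, Szegedy [17] conjectured that an irredundant cover of an abelian group $A$ by $m$ cosets $x_i+H_i$ satisfies $|A:\bigcap H_i|\le\exp(O(m))$. Nagy, Pach and Tomon [11] proved the bound $\exp(O(m\log\log m))$.

**Theorem 5.** Every such cover satisfies $|A:\bigcap H_i|\le10^{200(m-1)}$.

The constants are not optimized. In particular, the conjecture of Jacobsen and Salas that $6$ suffices in Theorem 1 remains open.

### Method

One step resembles the idea behind Brylawski's tensor product formula and its signed version by Diao, Hetyei and Hinson [2]. One distinguishes an element and sorts configurations according to whether they close a circuit through it. This produces two pointed polynomials, $T_L$ and $T_C$, tied to the Tutte polynomials of minors by a linear system.

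We distinguish a whole independent set, and sort configurations by which distinguished elements lie on circuits. This gives a large linear system, equation (8), among the characteristic polynomials of the contractions of $M$. We choose the distinguished sets so that a maximum principle applies to this system.

Two ideas are borrowed. The use of the system resembles that of the Mayer–Montroll equations in statistical mechanics. Counting sets through disjoint percolation events follows the approach of Easo, Severo and Tassion [4] to cutsets.

## 2. Light matroids and the main proposition

We use standard matroid terminology [14]. Fix a real number $\lambda\ge1$, and put
$$L=20\lambda,\qquad K=K(\lambda)=4\cdot3^{\lambda+1}L^4,\qquad \rho=\frac1{16K^2},\qquad a=K^{-5}.$$

Call a loopless matroid of positive rank **$\lambda$-light** if a uniformly random basis $B$ satisfies
$$\Pr(I\subseteq B)\ge\lambda^{-|I|}\quad\text{for every independent set }I.$$
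Summing over the singletons of a set $A$, and using $|A\cap B|\le r(A)$, gives
$$|A|\le\lambda\, r(A).\tag{1}$$

**Lemma 6.** If $M$ has positive rank and at most $\lambda^{r(M)}$ bases, then $M/H$ is $\lambda$-light for some proper flat $H$.

*Proof.* Write $b(\cdot)$ for the number of bases. Choose a proper flat $H$ of maximum rank with $b(M/H)\le\lambda^{r(M/H)}$. One exists, since $\mathrm{cl}(\emptyset)$ qualifies. The matroid $N=M/H$ is loopless. If $I\ne\emptyset$ is independent in $N$, the number of bases of $N$ containing $I$ is
$$b\big(M/\mathrm{cl}(H\cup I)\big)\ge\lambda^{r(N)-|I|}\ge\lambda^{-|I|}b(N).$$
The first inequality holds by the choice of $H$, or trivially if $I$ spans $N$. ∎

The rank-one case of this conclusion is a cocircuit of size at most $\lambda$. Light contractions will play the role that small cocircuits play in Oxley's argument.

The following proposition is a local lemma for matroids. The value $\mu(\emptyset)$ is not assumed to be nonnegative, which is what allows non-integer $q$.

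**Proposition 7.** Let $N$ be a $\lambda$-light matroid on $W$, and let $0<p\le K^{-10}$. Let $\mu:2^W\to\mathbb R$, and write $\hat\mu(S)=\sum_{Z\supseteq S}\mu(Z)$. Suppose that

1. $\mu(Z)\ge0$ for all $Z\ne\emptyset$;
2. $\hat\mu(\emptyset)>0$;
3. $\hat\mu(S\cup\{g\})=p\,\hat\mu(S)$ whenever $g\notin\mathrm{cl}(S)$.

Then $\mu(\emptyset)\ge2^{-r(N)}\hat\mu(\emptyset)$.

Sections 3–5 prove this proposition. Throughout them, $N$ is $\lambda$-light and all ranks and closures are taken in $N$.

## 3. Random sets in a light matroid

Write
$$r(S|X)=r(S\cup X)-r(X),\qquad \sqcap(S,X)=r(S)-r(S|X).$$
By submodularity, $\sqcap$ is nonnegative and increasing in each argument. The sets $S$ and $X$ are **skew** if $\sqcap(S,X)=0$. Since $N$ is loopless, this holds exactly when they are disjoint and no circuit in $S\cup X$ meets both.

Let $\mathcal I(X)$ be the family of independent sets $I$ such that $g\in\mathrm{cl}(X\cup(I-g))$ for every $g\in I$. It contains $\emptyset$. Removing $g$ from a set $I$ lowers $\sqcap(I,X)$ exactly when it lowers $r(I)$ but not $r(I\cup X)$. Hence
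$$\text{if }\sqcap(I-g,X)<\sqcap(I,X)\text{ for all }g\in I,\text{ then }I\in\mathcal I(X).\tag{2}$$

A **$y$-random** subset includes each element independently with probability $y$.

**Lemma 8.** For every $X\subseteq W$, we have $\sum_{I\in\mathcal I(X)}(2\lambda)^{-|I|}\le2^{r(X)}$.

*Proof.* Fix a basis $B$, and let $N_B$ be the matroid on $B$ with rank function $r(\cdot|X)$. Its nullity is $r(X)$. The members of $\mathcal I(X)$ contained in $B$ are exactly the unions of circuits of $N_B$.

Let $S$ be a $\frac12$-random subset of $B$. Given a union of circuits $I$, fix a basis $J$ of $N_B/I$. Then $|B\setminus(I\cup J)|\le r(X)$, so the event $I\subseteq S\subseteq I\cup J$ has probability at least $2^{-|I|-r(X)}$. On this event, $I$ is the union of all circuits of $N_B$ in $S$. These events are therefore disjoint, and
$$\sum_{I\in\mathcal I(X),\ I\subseteq B}2^{-|I|}\le2^{r(X)}.$$
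Average over $B$ and use lightness. ∎

**Lemma 9.** For every $X\subseteq W$, a $\frac1{5\lambda}$-random subset of $W$ is skew to $X$ with probability at least $2^{-r(X)}$.

*Proof.* Put $y=1/(5\lambda)$ and $u=y/(1-y)\le1/(4\lambda)$. An *$X$-chain* is a possibly empty sequence $(I_1,\dots,I_m)$ of disjoint nonempty sets with $I_1\in\mathcal I(X)$ and $I_{i+1}\in\mathcal I(I_i)$. Give it weight $u^{|I_1|+\dots+|I_m|}$.

The total weight of $X$-chains of length at most $m$ is at most $2^{r(X)}$. This follows by induction on $m$, for all $X$ at once, because Lemma 8 gives
$$1+\sum_{\emptyset\ne I\in\mathcal I(X)}u^{|I|}2^{|I|}\le2^{r(X)}.$$

We claim that every set $S$ is the disjoint union of the members of an $X$-chain and a set $S_0$ skew to $X$. Use induction on $|S|$, again for all $X$. If $S$ is skew to $X$, take the empty chain. Otherwise choose a minimal $I\subseteq S$ with $\sqcap(I,X)=\sqcap(S,X)$. It is nonempty and lies in $\mathcal I(X)$ by (2). By induction, $S\setminus I$ splits into an $I$-chain and a set $S_0$ skew to $I$. Since $\sqcap(S_0\cup I,X)=\sqcap(I,X)$,
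$$r(S_0\cup I\cup X)=r(S_0\cup I)-r(I)+r(I\cup X)=r(S_0)+r(I\cup X).$$
So $S_0$ is skew to $I\cup X$, and hence to $X$. This proves the claim.

Summing $u^{|S|}$ over all $S$ now gives
$$(1+u)^{|W|}\le2^{r(X)}\sum_{S_0\text{ skew to }X}u^{|S_0|},$$
which is the assertion. ∎

Let $\mathrm{att}_X(S)$ be the set of $g\in S$ whose connected component in $N|(X\cup S)$ meets $X$. For $g\notin X$, this means that some circuit in $X\cup S$ contains $g$ and meets $X$. The set $\mathrm{att}_X(S)$ is increasing in both $X$ and $S$.

Call $T$ **$X$-attached** if $\mathrm{att}_X(T)=T$. The empty set and every set $\mathrm{att}_X(S)$ are $X$-attached. Moreover,
$$\text{if }T\subseteq S\text{ is }X\text{-attached and }S\setminus T\text{ is skew to }X\cup T,\text{ then }\mathrm{att}_X(S)=T.\tag{3}$$

For a $\frac1L$-random set $S\subseteq W$, define
$$\pi_g(X)=\Pr\big(g\in\mathrm{att}_X(S)\big),\qquad\Phi(X)=\sum_{g\in W}\pi_g(X).$$
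Each $\pi_g(X)$ is increasing in $X$ and is at most $1/L$.

**Lemma 10.** For every $X\subseteq W$, we have $\Phi(X)\le r(X)$.

*Proof.* First let $S$ be $\frac1{5\lambda}$-random, and let $T$ be $X$-attached. The event $T\subseteq S$ is independent of $S\setminus T$. So (3) and Lemma 9 give
$$\Pr(\mathrm{att}_X(S)=T)\ge(5\lambda)^{-|T|}\,2^{-r(X)-|T|}.$$
Summing over $X$-attached $T$ yields $\sum_T(10\lambda)^{-|T|}\le2^{r(X)}$.

Now let $S$ be $\frac1L$-random. By Jensen's inequality,
$$2^{\Phi(X)}\le\mathbb E\,2^{|\mathrm{att}_X(S)|}\le\sum_T(2/L)^{|T|}\le2^{r(X)}.\qquad∎$$

## 4. Choosing the distinguished set

In this section $X$ is an independent set of size $k\ge1$, and $t(T)=r(T|X)$. We first remove $O_\lambda(k)$ elements so that few attached sets remain.

**Lemma 11.** There is a set $D\supseteq\mathrm{cl}(X)$ with $|D|\le9k/\rho$ such that the family $\mathcal T$ of $X$-attached subsets of $W\setminus D$ satisfies
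$$\sum_{T\in\mathcal T}2^{|T|}K^{-t(T)}\le e^{\rho k}.$$

*Proof.* We take $D=D_0\cup D_1$, with $D_0$ and $D_1$ defined in the first two steps.

*Step 1: removing a dense part.* Choose $D_0$ to maximize $|D_0|-(\lambda+1)t(D_0)$. Then $D_0\supseteq\mathrm{cl}(X)$. By maximality and submodularity,
$$|A|\le(\lambda+1)\,t(A)\qquad\text{for all }A\subseteq W\setminus D_0.\tag{4}$$
Comparison with the empty set, together with (1), gives
$$(\lambda+1)t(D_0)\le|D_0|\le\lambda\big(k+t(D_0)\big).$$
Hence $t(D_0)\le\lambda k$ and $|D_0|\le\lambda(\lambda+1)k\le k/\rho$.

*Step 2: removing elements that are likely to be attached.* Choose $Y\supseteq X$ to maximize $\Phi(Y)-2r(Y)$. By Lemma 10 and comparison with $X$,
$$-r(Y)\ge\Phi(Y)-2r(Y)\ge-2k.$$
Thus $\Phi(Y)\le r(Y)\le2k$. Maximality also gives $\Phi(Y\cup T)-\Phi(Y)\le2|T|$ for every $T$.

Let $D_1=\{g:\pi_g(Y)\ge\rho/4\}$. Then $|D_1|\le8k/\rho$, so $|D|\le9k/\rho$. For every $T$, using $\pi_g(X\cup T)\le\pi_g(Y\cup T)\le1/L$, we obtain
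$$\sum_{g\notin D}\pi_g(X\cup T)^2\le\sum_{g\notin D}\pi_g(Y)^2+\frac2L\big(\Phi(Y\cup T)-\Phi(Y)\big)\le\frac{\rho k}2+\frac{4|T|}L.\tag{5}$$

*Step 3: counting by size.* Let $S$ be an $L^{-2}$-random subset of $W\setminus D$, and fix $T\in\mathcal T$. List $W\setminus(D\cup T)$ as $g_1,\dots,g_n$. Define two sequences of events:

- $\mathcal E_i$ is the decreasing event that $S\cap\{g_1,\dots,g_i\}$ is skew to $X\cup T$;
- $\mathcal A_i$ is the increasing event that $g_i\in\mathrm{att}_{X\cup T}(S)$.

If $\mathcal E_{i-1}$ holds and $\mathcal E_i$ fails, then $g_i\in S$ and some circuit in $S\cup X\cup T$ contains $g_i$ and meets $X\cup T$. So $\mathcal A_i$ holds.

Harris's inequality [7] states that an increasing event and a decreasing event are nonpositively correlated under a product measure. It gives
$$\Pr(\mathcal E_i\text{ fails}\mid\mathcal E_{i-1})\le\Pr(\mathcal A_i)\le\pi_g(X\cup T)^2\qquad(g=g_i).$$
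For the last inequality, realize $S$ as a subset of the intersection of two independent $\frac1L$-random subsets of $W$. If $g_i$ is attached in $S$, then it is attached in both.

Using $1-x\ge e^{-2x}$ on $[0,\frac12]$, inequality (5), and $L\ge20$, we get
$$\Pr(\mathcal E_n)\ge e^{-\rho k-8|T|/L}\ge e^{-\rho k}2^{-|T|}.$$
The event $T\subseteq S$ is independent of $\mathcal E_n$. By (3), $\Pr(\mathrm{att}_X(S)=T)\ge e^{-\rho k}(2L^2)^{-|T|}$. Therefore
$$\sum_{T\in\mathcal T}(2L^2)^{-|T|}\le e^{\rho k}.\tag{6}$$

*Step 4: counting by rank.* Given $T\in\mathcal T$, choose a maximal $X$-attached set $T_0\subseteq T$ subject to $|T_0|\le2t(T_0)$. Put $V=X\cup T_0$. We claim that $T\subseteq\mathrm{cl}(V)$.

Suppose that $T'=T\setminus\mathrm{cl}(V)$ is nonempty. Since $T$ is $X$-attached, $T'$ is not skew to $(X\cup T)\setminus T'$. That set has the same closure as $V$, so $T'$ is not skew to $V$.

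Choose a minimal $P\subseteq T'$ that is not skew to $V$. By (2), $P$ is independent, and by minimality $r(P|V)=|P|-1$. Also $|P|\ge2$, because $P$ avoids $\mathrm{cl}(V)$. Hence $|P|\le2r(P|V)$. Some circuit in $P\cup V$ meets both sets, and by minimality it contains $P$. Thus $T_0\cup P$ is $X$-attached and has size at most $2t(T_0\cup P)$. This contradicts the choice of $T_0$ and proves the claim.

So $t(T)=t(T_0)$, and $T$ is a subset of $\mathrm{cl}(X\cup T_0)\setminus D$. By (4), this set has at most $(\lambda+1)t(T_0)$ elements. The sets $T$ assigned to a given $T_0$ therefore contribute at most
$$3^{(\lambda+1)t(T_0)}K^{-t(T_0)}=(2L^2)^{-2t(T_0)}\le(2L^2)^{-|T_0|}$$
to the sum in the lemma. Sum over $T_0$ and apply (6). ∎

One difficulty remains: a small set $T$ may put almost all of $X$ on circuits. We handle this by dropping a few elements of $X$. For $X'\subseteq X$ and $T\in\mathcal T$, define

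- $j(T)$, the number of elements of $X'$ that are coloops of $N|(X'\cup T)$;
- $\ell(T)=r(X\cup T)-r(X'\cup T)$.

**Lemma 12.** There is a set $X'\subseteq X$ such that
$$K^{\,2\ell(T)-j(T)-t(T)}\le e^{-\rho k}\qquad\text{for all }T\in\mathcal T.\tag{7}$$
For this set, $j(T)+t(T)\ge1$ for all $T\in\mathcal T$, and $|X'|>2k/3$.

*Proof.* Write $X=\{x_1,\dots,x_k\}$. Form $X'$ by deleting each $x_i$ in turn, independently, with probability $\eta=4\rho=1/(4K^2)$. Let $X_i$ be what remains of $X$ just before step $i$.

Fix $T\in\mathcal T$, and define $w_i$ by the following table.

| | $x_i$ deleted | $x_i$ kept |
|---|---|---|
| $x_i$ lies on no circuit in $X_i\cup T$ | $K^2$ | $1/4$ |
| $x_i$ lies on a circuit in $X_i\cup T$ | $1/2$ | $1$ |

The row is determined by the earlier steps. The conditional mean of $w_i$ is at most $1/2$ in the first row and equals $1-\eta/2$ in the second. Hence $\mathbb E\prod_i w_i\le(1-\eta/2)^k\le e^{-2\rho k}$.

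We count the steps of each kind.

- The rank of $X_i\cup T$ drops exactly when a coloop is deleted. This happens $\ell(T)$ times.
- A kept coloop remains a coloop, so at most $j(T)$ coloops are kept.
- Deleting a non-coloop lowers the nullity of $X_i\cup T$ by one. The initial nullity is at most $|T|$, since $X$ is independent. So this happens at most $|T|$ times.

As $K\ge4$, it follows that $\prod_i w_i\ge K^{2\ell(T)-j(T)}2^{-|T|}$. By Lemma 11,
$$\mathbb E\sum_{T\in\mathcal T}K^{2\ell(T)-j(T)-t(T)}\le e^{-2\rho k}\sum_{T\in\mathcal T}2^{|T|}K^{-t(T)}\le e^{-\rho k}.$$
So some outcome satisfies (7). Inequality (7) forces $j(T)+t(T)>2\ell(T)\ge0$. For $T=\emptyset$ this reads $|X'|>2(k-|X'|)$. ∎

## 5. Proof of Proposition 7

For a nonempty independent set $I$, put
$$Q(I)=\sum_{I\subseteq Z\subseteq\mathrm{cl}(I)}\mu(Z)\ge0.$$
Let $R$ be the maximum of $a^{-|I|}Q(I)$ over these sets. Suppose it is attained at $X$, and let $k=|X|$. Take $D$, $\mathcal T$ and $X'$ from Lemmas 11 and 12. Write $\mu_+=\max(\mu(\emptyset),0)$. We will show that $R\le\mu_+$.

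**The linear relation.** For $S\subseteq W\setminus D$, let $U(S)$ be the set of elements of $X'$ that lie on a circuit in $X'\cup S$. Put $i(S)=|X'\setminus U(S)|$. The elements of $X'\setminus U(S)$ are coloops of $N|(X'\cup S)$. Removing them one at a time, hypothesis 3 gives
$$\hat\mu(X'\cup S)=p^{\,i(S)}\hat\mu\big(U(S)\cup S\big).$$
By inclusion–exclusion,
$$\sum_{X'\subseteq Z\subseteq D}\mu(Z)=\sum_{S\subseteq W\setminus D}(-1)^{|S|}\hat\mu(X'\cup S)=\sum_{Z\subseteq W}c(Z)\mu(Z),\tag{8}$$
where
$$c(Z)=\sum_{\substack{S\subseteq Z\setminus D\\ U(S)\subseteq Z}}(-1)^{|S|}p^{\,i(S)}.$$
The left side of (8) is at least $Q(X)=Ra^k$. This uses hypothesis 1, together with $\emptyset\ne X'\subseteq X$ and $D\supseteq\mathrm{cl}(X)$.

**The term $Z=\emptyset$.** We have $c(\emptyset)=p^{|X'|}$. Since $p\le a^2$ and $2|X'|\ge k+1$, this term contributes at most $a^{k+1}\mu_+$.

**Cancellation.** Suppose that $T=Z\setminus D$ is not $X$-attached. Choose $g\in T\setminus\mathrm{att}_X(T)$. No circuit in $X'\cup T$ contains $g$ and meets $X'$. So adding $g$ to a subset $S$ of $T-g$ does not change $U(S)$. The terms of $c(Z)$ cancel in pairs, and $c(Z)=0$.

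**The remaining terms.** Their total is at most
$$\sum_{T\in\mathcal T}\ \sum_{S\subseteq T}p^{\,i(S)}\sum_{\substack{U(S)\cup T\subseteq Z\subseteq D\cup T\\ Z\ne\emptyset}}\mu(Z).\tag{9}$$
Fix $T$ and $S$, and abbreviate $t(T),j(T),\ell(T),i(S)$ to $t,j,\ell,i$. Since $U(S)\subseteq U(T)$, we have $i\ge j$. Choose a basis $I_0$ of $U(S)\cup T$. Then
$$|I_0|\ge r(X'\cup T)-i=k+t-\ell-i.$$
Each $Z$ in the innermost sum has a basis $I_0\cup J$ with $J\subseteq D\setminus I_0$. This basis is nonempty, as $N$ is loopless, and $\mu(Z)$ is a term of $Q(I_0\cup J)$. By the definition of $R$, the innermost sum is at most $Ra^{|I_0|}(1+a)^{|D|}$.

Since $K\ge2304$, we have $a|D|\le9ak/\rho\le\rho k$. Using $p\le a^2$ and $i\ge j$, we see that (9) is at most
$$Ra^ke^{\rho k}\sum_{T\in\mathcal T}2^{|T|}a^{\,j+t-\ell}.$$
By Lemma 12, including the fact that $j+t\ge1$,
$$a^{\,j+t-\ell}=K^{-5(j+t)/2}\big(K^{2\ell-j-t}\big)^{5/2}\le K^{-t-1}e^{-2\rho k}.$$
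Lemma 11 now shows that (9) is at most $Ra^k/K$.

**Conclusion.** Equation (8) gives $R\le a\mu_++R/K$, and hence $R\le\mu_+$. Every nonempty $Z$ has a nonempty basis, so
$$\hat\mu(\emptyset)\le\mu_++\sum_{I}Q(I)\le\mu_+(1+a)^{|W|}\le2^{r(N)}\mu_+.$$
The last step uses (1) and $a\lambda<\ln2$. Since $\hat\mu(\emptyset)>0$, we get $\mu_+>0$. Thus $\mu_+=\mu(\emptyset)$, and the proposition follows. ∎

## 6. Proofs of the main results

**Theorem 13.** Let $M$ be a loopless matroid such that every simple minor $M'$ has at most $\lambda^{r(M')}$ bases. Then $\chi_M(q)\ge(q/2)^{r(M)}$ for all real $q\ge K(\lambda)^{10}$.

*Proof.* Use induction on the size of the ground set $E$. We may assume that $M$ is simple and nonempty. By Lemma 6, there is a proper flat $H$ such that $N=M/H$ is $\lambda$-light. Put $W=E\setminus H$. For $Z\subseteq W$, define
$$\mu(Z)=q^{-r(M)}\chi_{M/Z}(q)=\sum_{Z\subseteq A\subseteq E}(-1)^{|A\setminus Z|}q^{-r_M(A)}.$$
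When we sum over $S\subseteq Z\subseteq W$, only the sets $A$ with $A\cap W=S$ survive. Hence
$$\hat\mu(S)=\sum_{C\subseteq H}(-1)^{|C|}q^{-r_M(C\cup S)}.$$

We check the hypotheses of Proposition 7 with $p=1/q$.

1. If $Z\ne\emptyset$, then either $M/Z$ has a loop and $\mu(Z)=0$, or $\mu(Z)>0$ by induction.
2. By induction, $\hat\mu(\emptyset)=q^{-r_M(H)}\chi_{M|H}(q)\ge2^{-r_M(H)}$.
3. If $g\notin\mathrm{cl}_N(S)$, then $g\notin\mathrm{cl}_M(H\cup S)$. Adding $g$ to $S$ raises every rank in the formula for $\hat\mu(S)$ by one.

The proposition gives $q^{-r(M)}\chi_M(q)=\mu(\emptyset)\ge2^{-r(N)-r_M(H)}=2^{-r(M)}$. ∎

**Proof of Theorem 1.** Cographic matroids form a minor-closed class. A simple cographic matroid of rank $r$ comes from a connected graph $(V,E)$ with no edge cut of size one or two. If $|V|=1$, then $|E|=r$. Otherwise all degrees are at least three, so $r=|E|-|V|+1>|E|/3$.

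In either case there are at most $\binom{3r}{r}\le(27/4)^r$ bases. Since $K(27/4)\le4\cdot3^8\cdot135^4<10^{13}$, Theorem 13 applies. ∎

**Proof of Theorem 2.** A matroid of rank $r$ with at most $dr$ elements has at most $(ed)^r\le(3d)^r$ bases. For $d\ge1$,
$$K(3d)=12\cdot27^d(60d)^4\le(12\cdot27\cdot60^4)^d<10^{10d}.\tag{10}$$
Apply Theorem 13 with $\lambda=3d$. ∎

**Proof of Corollary 3.** The characteristic polynomials of $U_{2,n}$ and $M(K_n)$ both vanish at $n-1$, so the condition is necessary.

For sufficiency we use the linear case of the Growth Rate Theorem, due to Geelen and Whittle [5]. It states that if a minor-closed class omits some $U_{2,n}$ and some $M(K_n)$, then there is a constant $d$ such that every simple member $M$ has at most $d\,r(M)$ elements. Now apply Theorem 2. ∎

**Proof of Corollary 4.** Put $s=1/q+1/v>0$. Substituting $1/v=s-1/q$ and expanding gives
$$v^{-|E|}Z_G(q,v)=\sum_{A\subseteq E}s^{|E\setminus A|}\sum_{C\subseteq A}\Big(-\frac1q\Big)^{|A\setminus C|}q^{\kappa(C)}=\sum_{A\subseteq E}s^{|E\setminus A|}q^{|V|-|A|}F_{(V,A)}(q).$$
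A graph with a bridge has zero flow polynomial. So every term is nonnegative by Theorem 1, and the term $A=\emptyset$ is positive. ∎

For Theorem 5, we first treat covers by hyperplanes.

**Lemma 14.** Suppose that $m$ affine hyperplanes form an irredundant cover of $\mathbb F_q^n$, where $n\ge1$, and that their normal vectors span $\mathbb F_q^n$. Then $q^n<10^{100m}$.

*Proof.* Put $d=m/n\ge1$, and suppose that $q\ge10^{100d}$. The matroid $M$ of the normal vectors has at most $(3d)^n$ bases. By Lemma 6, some proper flat $H$ gives a $3d$-light contraction $N=M/H$, on a ground set $W$.

Choose $x\in\mathbb F_q^n$ uniformly. For $Z\subseteq W$, let $\mu(Z)$ be the probability that $Z$ is exactly the set of members of the cover containing $x$. Then $\hat\mu(S)$ is the probability that $x$ lies on every hyperplane in $S$ and on none in $H$.

Hypothesis 1 of Proposition 7 is clear, and hypothesis 2 follows from irredundancy. A linear form outside the span of some other forms takes a uniform value at $x$, independently of their values. This gives hypothesis 3 with $p=1/q$. By (10) the proposition applies, so $\mu(\emptyset)>0$. Thus some point is uncovered, a contradiction. ∎

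**Proof of Theorem 5.** By a theorem of B. H. Neumann (see [11]), $\bigcap H_i$ has finite index. Passing to the quotient, we may assume that $A$ is finite and $\bigcap H_i=0$.

We use the following reduction, proved in [11, Section 4] following Szegedy [17].

> Suppose that, for each prime $p$ and each $n\ge1$, every irredundant cover of $\mathbb F_p^n$ by affine hyperplanes with spanning normals has at least $1+c_pn$ members. Then every irredundant coset cover of an abelian group of order $\prod_p p^{n_p}$, whose subgroups have trivial intersection, has at least $1+\sum_p c_pn_p$ members.

A hyperplane cover has $m'\ge2$ members, so $m'\le2(m'-1)$. By Lemma 14 we may therefore take $c_p=(\log_{10}p)/200$. The reduction gives $m-1\ge(\log_{10}|A|)/200$, as required. ∎
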